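\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode,float}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{remark}{Remark}
\let\Pr\relax
\DeclareMathOperator*{\Pr}{\mathbb{P}}
\newcommand{\bcc}{\mathbf{BCC}}
\newcommand{\reduce}{\textsf{Reduce}}
\newcommand{\repair}{\textsf{Repair}}
\newcommand{\etalchar}[1]{$^{#1}$}

\title{Connectivity and spanning forests in $O(\log\log n)$ rounds\\ of the broadcast congested clique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the broadcast congested clique, each of the $n$ vertices of a graph knows its own neighbors, and in every round it writes one $O(\log n)$-bit message that all vertices can read. We prove that a spanning forest can be computed in this model in $O(\log\log n)$ rounds with high probability. The algorithm uses only private coins and never errs. To our knowledge the best previous bound, even for deciding connectivity with shared randomness, was $O(\log n/\log\log n)$ \cite{JN17}. Each vertex sends $O(\log n\log\log n)$ bits in total, while $\Omega(\log n)$ bits are necessary for computing connected components \cite{PP19}. This determines the round complexity of that problem, up to a factor of $O(\log\log n)$, for every message length between $1$ and $\log n$.

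The main step lowers the number of edges for which a vertex is responsible from $\Delta$ to roughly $\Delta^{2/3}$ in four rounds. It runs a long adaptive search on a random sample of the vertices, and it needs the sample to remain representative on sets that the search itself produces. We obtain this with an argument resembling the lower bound for universal relation of Kapralov et al.\ \cite{KNPWWY17}: noise is injected into the interaction, and the hidden randomness is revealed only gradually. Here the noise consists of blank messages, which prevent the search from learning about the part of the sample it has not yet examined.
\end{abstract}

\section{Introduction}\label{sec:intro}

In the broadcast congested clique $\bcc(b)$, an undirected graph $G$ on the vertex set $[n]$ is distributed among $n$ players, one for each vertex. Player $v$ initially knows $n$ and the names of the neighbors of $v$. In each round, every player writes a $b$-bit message on a board that all players read. Local computation is free. The standard choice is $b=\Theta(\log n)$, so that a message holds a constant number of vertex names. In the {\em spanning forest} problem, all players must finish knowing the same spanning forest of $G$. They then also know the connected components of $G$, and in particular whether $G$ is connected.

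Bor\r{u}vka's algorithm solves this problem in $O(\log n)$ rounds, and Jurdzi\'nski and Nowicki \cite{JN17} improved this to $O(\log n/\log\log n)$. Much more is possible in the {\em unicast} congested clique, where a player may send a different message to each other player. There the round complexity fell from $O(\log\log n)$ \cite{LPPP05} to $O(\log\log\log n)$ \cite{HPPSS15}, $O(\log^* n)$ \cite{GP16}, and finally $O(1)$ \cite{JN18}. Those algorithms let a single vertex send out up to $n$ words per round, so they do not carry over to broadcast. For broadcast, Pai and Pemmaraju \cite{PP19} proved that computing connected components takes $\Omega((\log n)/b)$ rounds even with randomization. Measured in bits sent by each vertex, the complexity was thus only known to lie between $\Omega(\log n)$ and $O(\log^2 n/\log\log n)$; see Figure~\ref{fig:table}.

\begin{figure}[h]
\centering
\begin{tabular}{|c|c|c|c|}
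\hline
reference & rounds & bits per vertex, in total & coins\\
\hline
Bor\r{u}vka & $O(\log n)$ & $O(\log^2 n)$ & none\\
\cite{AGM12} & $1$ & $O(\log^3 n)$ & shared\\
\cite{MT16} & $O(r)$ & $O(rn^{1/r}\log n)$ & none\\
\cite{JN17} & $O(\log n/\log\log n)$ & $O(\log^2 n/\log\log n)$ & none\\
this work & $O(\log\log n)$ & $O(\log n\log\log n)$ & private\\
\hline
\cite{NY19,Yu21} & $1$ & $\Omega(\log^3 n)$ & allowed\\
\cite{PP19} & any & $\Omega(\log n)$ & allowed\\
\hline
\end{tabular}
\caption{Upper and lower bounds for computing connected components by broadcast.}\label{fig:table}
\end{figure}

\paragraph{Universal relation and the cost of one round.} The one-round case is well understood. The sketch of Ahn, Guha and McGregor \cite{AGM12} needs $O(\log^3 n)$ bits per vertex. Nelson and Yu \cite{NY19} showed that this is optimal for spanning forest, by reduction from the tight bound for universal relation in \cite{KNPWWY17}. Yu \cite{Yu21} extended the lower bound to deciding connectivity. The source of hardness is that the one important edge of a vertex may be hidden among many edges that turn out to be redundant. Interaction helps, since a vertex can learn from the board which of its edges have become redundant. However, in the known interactive algorithms with short messages, a round is only guaranteed to shrink the number of unfinished components by a constant or logarithmic factor.

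A faster spanning forest algorithm has several immediate consequences. In the claims below, $r$ is the number of rounds that a given algorithm for spanning forest takes in $\bcc(O(\log n))$.

\begin{claim}\label{cl:bandwidth}
For $1\le b\le\log n$, spanning forest can be solved in $O(r(\log n)/b)$ rounds of $\bcc(b)$.
\end{claim}
\begin{proof}
Send each message in pieces of $b$ bits.
\end{proof}

\begin{claim}\label{cl:bip}
Bipartiteness can be decided in $r+1$ rounds.
\end{claim}
\begin{proof}
All players compute the same proper $2$-coloring of the forest. Each vertex then reports whether it has a neighbor in $G$ of its own color.
\end{proof}

\begin{claim}\label{cl:kconn}
Whether $G$ is $k$-edge-connected can be decided in $kr$ rounds.
\end{claim}
\begin{proof}
For $i=1,\ldots,k$, compute a spanning forest $F_i$ of $G\setminus(F_1\cup\cdots\cup F_{i-1})$. As in \cite{NI92}, for each cut either every $F_i$ crosses it, or $\bigcup_i F_i$ contains all of its edges. So $G$ is $k$-edge-connected iff $\bigcup_iF_i$ is.
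\end{proof}

This leaves the question of how small $r$ can be. Is the broadcast model exponentially slower than the unicast bound of \cite{LPPP05}, or can interaction bring the cost per vertex down to nearly one word?

\paragraph{Our main contribution:} We show that the second alternative holds.

\begin{theorem}\label{thm:main}
For every constant $c>0$ there is a private-coin algorithm in $\bcc(O(\log n))$ that always outputs a spanning forest of $G$, and that stops within $O(\log\log n)$ rounds with probability at least $1-n^{-c}$.
\end{theorem}

Claim~\ref{cl:bandwidth} and the lower bound of \cite{PP19} then give the following.

\begin{corollary}
For every $1\le b\le \log n$, the randomized round complexity of connected components in $\bcc(b)$ is $\Omega((\log n)/b)$ and $O((\log n\log\log n)/b)$.
\end{corollary}

By Claims~\ref{cl:bip} and~\ref{cl:kconn}, bipartiteness takes $O(\log\log n)$ rounds and $k$-edge-connectivity takes $O(k\log\log n)$ rounds, with high probability. We do not know whether the remaining factor of $\log\log n$ is necessary (see Remark~\ref{rem:open}).

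\subsection{Related work}

The sampling lemma of Karger, Klein and Tarjan \cite{KKT95} bounds the number of edges that are left between the components of a random subgraph. Holm, King, Thorup, Zamir and Zwick \cite{HKTZZ19} proved such a bound when each vertex samples its own edges. These results control the {\em total} number of remaining edges. That suffices with unicast, where the edges can be redistributed. With broadcast the remaining edges may all be incident to a few vertices, so we need a bound for every vertex. Our Lemma~\ref{lem:late} follows the deferred-decisions style of \cite{KKT95}.

Several other ingredients are borrowed. Labeling each vertex with the least vertex that reaches it is a device of Cohen \cite{Coh97}. Running a long process on a vertex sample, and letting the other vertices infer their own state from it, resembles round compression in massively parallel computation \cite{CLMMOS18}. To handle small degrees we use the shattering method \cite{Bec91,BEPS16}, and we finish the shattered pieces with a version of the algorithm of \cite{JN17}. We prove the versions we need in the appendix.

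Recent work studies one-round sketches for connectivity with tiny or zero error \cite{RT26,HL26}. It does not bear on the number of rounds needed with short messages.

\section{Overview of techniques}\label{sec:overview}

We call an edge {\em announced} once it has been written on the board, and we call the connected components of the announced edges {\em clusters}. The algorithm also keeps a subgraph $H\subseteq G$ of {\em live} edges. Each live edge has an orientation, and both of its endpoints know that it is live and how it is oriented. We write $N^+(y)$ for the set of out-neighbors of $y$ in $H$. Distances in $H$ ignore orientations.

The announced and live edges together will always have the same components as $G$. A live edge inside a cluster can therefore be deleted. If every out-degree is constant, then all live edges can be announced at once. Our goal is thus to lower the maximum out-degree $\Delta$ quickly.

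\subsection{Reducing out-degrees via masked links}

Here is a natural first attempt. Each vertex $y$ picks two random out-neighbors $a,b$ and announces its edges to them. We call this a {\em link} $a\to b$. Give every vertex $x$ the label $\ell(x)$, the smallest vertex from which $x$ is reachable by links. Then $x$ lies in the cluster of $\ell(x)$. Next let $s(y)$ be the smallest label in $N^+(y)$, and let $y$ announce an edge to a vertex with that label.

A live edge $y\to x$ now lies inside a cluster unless $s(y)<\ell(x)$. Each in-neighbor $y$ of $x$ had a chance of at least $1/\Delta^2$ to pass the label $s(y)$ on to $x$, so only $O(\Delta^2\log n)$ edges into $x$ survive. Reversing the survivors gives out-degree $O(\Delta^2\log n)$, which is worse than before. This procedure does bound the {\em total} degree, however, and we will use it for that purpose.

To make progress, we allow links only between vertices of a random sample $R$ of density $\rho$. A vertex has at most about $\Lambda\approx\rho\Delta$ out-neighbors in $R$. The chance of passing on a label thus rises to about $1/\Lambda^2$, and a vertex $x\in R$ has fewer than $m\approx\Lambda^2\log n$ in-neighbors $y$ with $s(y)<\ell(x)$.

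Vertices outside $R$ have no label, so we give every vertex a substitute. Let $t(x)$ be the $m$th smallest value of $s$ among the in-neighbors of $x$, and let $x$ join the cluster of $t(x)$. A live edge $y\to x$ is then of one of three kinds.
\begin{itemize}
\item If $s(y)=t(x)$, it lies inside a cluster and is deleted.
\item If $s(y)<t(x)$, it is reversed. This gives $x$ fewer than $m$ new out-edges.
\item If $s(y)>t(x)$, it stays with $y$.
\end{itemize}
For $x\in R$ we have $t(x)\ge\ell(x)\ge s(y)$. So the set of out-neighbors that stay with $y$ is disjoint from $R$. A set that is fixed in advance and misses $R$ has size $O((\log n)/\rho)$ with high probability. If the same were true here, then $\rho=\Delta^{-2/3}$ would give out-degree $O(\Delta^{2/3}\log n)$.

The difficulty is that this set is not fixed in advance. It is the outcome of a search that makes many adaptive queries to the links, and the links depend on $R$. Kapralov et al.\ \cite{KNPWWY17} face the same difficulty when they query one randomized message many times. In their first proof, they inject random noise so that the interaction carries little information about the hidden randomness. In their second, they reveal a random permutation piece by piece so that the rest stays uniform. Our analysis resembles both proofs in these respects.

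We reveal $R$ one vertex at a time as the search proceeds. The end $b$ of a link of $y$ can be revealed safely, by scanning $N^+(y)$ in random order until a member of $R$ appears. The start $a$ is more delicate. If $a$ were uniform in $N^+(y)\cap R$, the answer to the query ``does the link of $y$ start at $r$?'' would be yes with probability $1/|N^+(y)\cap R|$. This leaks information about vertices that have not been examined, and the leaks from different $y$ accumulate.

We therefore add noise. Vertex $y$ pads its list of sampled out-neighbors with blanks to a fixed length $\Lambda$, picks a random entry, and stays silent if the entry is blank. As long as the list does not overflow, the answers then have a distribution that does not depend on the unexamined part of $R$. Since this masking is exact, we do not need the quantitative mutual information bound of \cite{KNPWWY17}.

The outcome is the following lemma, proved in Section~\ref{sec:reduce}. It has a parameter $\tau$ in place of $\log n$, because we must also use it when $\Delta$ is much smaller than $\log n$.

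\begin{lemma}\label{lem:reduce}
Suppose $H$ has out-degree at most $\Delta$, and let $\Delta,\tau\ge1$. There is a four-round procedure $\reduce$ that announces edges, deletes the live edges inside clusters, and reorients the other live edges. It has two modes, (a) and (b), and mode (a) requires $\tau\le\Delta^{1/3}$. In either mode there is a random set $B\subseteq[n]$ with the following properties, where distances refer to $H$ before the call.
\begin{enumerate}
\item For every set $Z$ of vertices at pairwise distance at least $3$, $\Pr(Z\subseteq B)\le(3e^{-\tau/3})^{|Z|}$.
\item Every vertex at distance more than $3$ from $B$ ends with out-degree at most $60\tau\Delta^{2/3}$ in mode (a), and with total degree at most $8\tau\Delta^2$ in mode (b).
\end{enumerate}
\end{lemma}

\subsection{From out-degree reduction to a spanning forest}

Suppose $H$ has total degree at most $D$, and set $\tau=D^{0.01}$. Two calls in mode (a) bring the out-degree down to $D^{0.48}$, and one call in mode (b) then brings the total degree down to $D^{0.98}$. After $O(\log\log n)$ such phases the degree is constant.

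While $D$ exceeds a suitable power of $\log n$, the set $B$ is empty with high probability. In the last $O(\log\log\log n)$ phases it need not be empty. By then, however, the degree is polylogarithmic, so the neighborhood of $B$ breaks into pieces of polylogarithmic size. These pieces can be solved deterministically in $O(\log\log n/\log\log\log n)$ rounds per phase. Section~\ref{sec:forest} gives the details.

\section{Reducing out-degrees via masked links}\label{sec:reduce}

\subsection{The procedure}

The two modes differ only in their parameters. We set
\[
(\rho,\Lambda)=\begin{cases}(\Delta^{-2/3},\ \lceil 6\Delta^{1/3}\rceil)&\text{in mode (a)},\\ (1,\ \lceil\Delta\rceil)&\text{in mode (b)},\end{cases}
\qquad m=\lceil\tau\Lambda(\Lambda+1)\rceil,\qquad \kappa=\lceil\tau/\rho\rceil .
\]
Given the sample $R$, write $R_y=N^+(y)\cap R$. We call $y$ {\em crowded} if $|R_y|>\Lambda$. The procedure is Algorithm~\ref{algo:reduce}. Each message in it consists of $O(1)$ vertex names, and both endpoints of an edge can carry out the last two lines.

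\begin{algorithm}[H]
\caption{The procedure $\reduce$.}\label{algo:reduce}
\begin{algorithmic}[1]
\State {\bf Round 1.} Each vertex joins $R$ independently with probability $\rho$, and says whether it did.
\State {\bf Round 2.} Each $y$ draws a uniform slot $j_y\in[\Lambda]$ and a uniform ordering $\sigma_y$ of $N^+(y)$. If $y$ is crowded or $j_y>|R_y|$, it stays silent. Otherwise, let $a_y$ be the $j_y$th smallest element of $R_y$, and let $b_y$ be the first element of $\sigma_y$ that lies in $R$. Then $y$ broadcasts the link $a_y\to b_y$, thereby announcing its edges to $a_y$ and $b_y$.
\State For each $r\in R$, everyone computes $\ell(r)$, the smallest vertex of $R$ from which $r$ is reachable by a directed path of zero or more links.
\State {\bf Round 3.} Each $y$ broadcasts $s(y)=\min_{r\in R_y}\ell(r)$, which is $\infty$ if $R_y=\emptyset$. If $s(y)<\infty$, it announces an edge to a vertex attaining the minimum.
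\State {\bf Round 4.} Each $x$ broadcasts $t(x)$, the $m$th smallest value of $s$ among its in-neighbors, counted with multiplicity. This is $\infty$ if it has fewer than $m$ in-neighbors. If $t(x)<\infty$, it announces an edge to an in-neighbor $y$ with $s(y)=t(x)$.
\State Delete every live edge whose endpoints lie in the same cluster.
\State Reverse every remaining live edge $y\to x$ with $s(y)<t(x)$.
\end{algorithmic}
\end{algorithm}

By construction, each $r\in R$ lies in the cluster of the vertex $\ell(r)$. Consequently each vertex $v$ lies in the cluster of $s(v)$ and in the cluster of $t(v)$, whenever these values are finite.

\subsection{Analysis}

Throughout this section, in-neighbors, out-neighbors and distances refer to $H$ before the call.

We analyze the labels through the search in Algorithm~\ref{algo:search}. No player runs this search. Besides recomputing the labels on $R$, it assigns a value to each vertex outside $R$.

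\begin{algorithm}[H]
\caption{The search used in the analysis.}\label{algo:search}
\begin{algorithmic}[1]
\For{$i=1,\ldots,n$} \Comment{epoch $i$}
 \State Touch vertex $i$
 \While{some touched vertex of $R$ has not been processed}
  \State Let $r$ be the smallest such vertex, and mark it processed
  \For{each in-neighbor $y$ of $r$, in increasing order}
   \If{$y$ has a link that starts at $r$}\label{line:query}
    \State Touch the elements of $\sigma_y$ in order, stopping after the first one in $R$
   \EndIf
  \EndFor
 \EndWhile
\EndFor
\end{algorithmic}
\end{algorithm}

Let $h(x)\le n$ be the epoch in which $x$ is first touched. We say that $y$ is {\em reached} at the first moment when line~\ref{line:query} is executed for $y$.

\begin{lemma}\label{lem:search}
For every $r\in R$ we have $h(r)=\ell(r)$. A vertex $y$ is reached in epoch $s(y)$, and it is never reached if $s(y)=\infty$.
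\end{lemma}
\begin{proof}
When $\sigma_y$ is scanned, the only vertex of $R$ that is touched is $b_y$. By induction on $i$, the vertices of $R$ touched by the end of epoch $i$ are therefore exactly those reachable by links from $R\cap[i]$. This gives $h(r)=\ell(r)$. Each $r\in R$ is processed in epoch $h(r)$, and $y$ is reached when the first vertex of $R_y$ is processed. This gives the second statement.
\end{proof}

There are two ways in which the search can go badly for a vertex.
\begin{itemize}
\item A vertex $x$ is {\em late} if at least $m$ of its in-neighbors $y$ have $s(y)<h(x)$.
\item A vertex $y$ is {\em unlucky} if at least $\kappa$ of its out-neighbors $x$ have $h(x)<s(y)$.
\end{itemize}

\begin{lemma}\label{lem:degree}
If $v$ is not unlucky and none of its out-neighbors is late, then $v$ ends with out-degree less than $\kappa+m$. In mode (b), if $v$ is not late, then $v$ ends with total degree less than $\Delta+m$.
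\end{lemma}
\begin{proof}
By the definition of $t(v)$, fewer than $m$ in-neighbors $y$ of $v$ have $s(y)<t(v)$. So $v$ gains fewer than $m$ out-edges by reversal.

Now consider an edge $v\to x$ that is neither deleted nor reversed, so that $s(v)\ge t(x)$. We claim that $h(x)<s(v)$. This is clear if $s(v)=\infty$. Otherwise $s(v)\ne t(x)$, since equality would put $v$ and $x$ in the same cluster. As $x$ is not late, $t(x)\ge h(x)$, and therefore $h(x)\le t(x)<s(v)$. Since $v$ is not unlucky, there are fewer than $\kappa$ such edges.

In mode (b) we have $R=[n]$, so every edge $y\to v$ satisfies $s(y)\le\ell(v)=h(v)$. If equality holds, then $y$ and $v$ lie in the same cluster and the edge is deleted. So if $v$ is not late, fewer than $m$ of its original in-edges remain, along with at most $\Delta$ original out-edges.
\end{proof}

The next two proofs use the following fact, which is immediate by induction on $N$. Suppose a random process performs a sequence of trials, and each trial succeeds with probability at least $q$ conditioned on everything before it. Then
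\begin{equation}\label{eq:trials}
\Pr(\text{at least $N$ trials take place and the first $N$ all fail})\le(1-q)^N .
\end{equation}

\begin{lemma}\label{lem:late}
Let $Z$ be a set of vertices at pairwise distance at least $3$. With probability at most $e^{-\tau|Z|}$, every vertex of $Z$ is late and no in-neighbor of a vertex of $Z$ is crowded.
\end{lemma}
\begin{proof}
Condition on any $R$ for which no in-neighbor of a vertex of $Z$ is crowded. The pairs $(j_y,\sigma_y)$ remain independent and uniform.

For each $x\in Z$, we perform a trial for each of the first $m$ in-neighbors of $x$ to be reached. No two vertices of $Z$ have a common neighbor, so each $y$ takes part in at most one trial. Suppose $y$ is reached while $r$ is being processed. The trial {\em succeeds} if $j_y$ is the slot of $r$ in $R_y$, and $x$ precedes every vertex of $R_y\setminus\{x\}$ in $\sigma_y$.

Neither the search so far nor the earlier trials depend on $(j_y,\sigma_y)$. Since $|R_y|\le\Lambda$, the conditional probability of success is at least $q=\frac1\Lambda\cdot\frac1{\Lambda+1}$. If the trial succeeds, then $\sigma_y$ is scanned at once and $x$ is touched, so $h(x)\le s(y)$ by Lemma~\ref{lem:search}.

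If $x$ is late, then its first $m$ in-neighbors to be reached all have $s(y)<h(x)$, so its $m$ trials take place and fail. By \eqref{eq:trials}, this happens for all $x\in Z$ with probability at most $(1-q)^{m|Z|}\le e^{-\tau|Z|}$.
\end{proof}

The next lemma is where the blanks are used.

\begin{lemma}\label{lem:unlucky}
Let $Z$ be a set of vertices at pairwise distance at least $3$. With probability at most $e^{-\tau|Z|}$, every vertex of $Z$ is unlucky and no vertex within distance $2$ of $Z$ is crowded.
\end{lemma}
\begin{proof}
Let $U=\bigcup_{y\in Z}N^+(y)$, which is a disjoint union. Let $W$ be the set of vertices that have an out-neighbor in $U$. Every vertex of $W$ is within distance $2$ of $Z$.

Let $\mathcal E$ be the event that, for every $y\in Z$, the set $N^+(y)$ has at least $\kappa$ elements and the first $\kappa$ of them to be touched all lie outside $R$. Every $r\in R_y$ has $h(r)\ge s(y)$ by Lemma~\ref{lem:search}. Hence $\mathcal E$ occurs whenever all vertices of $Z$ are unlucky. It suffices to show that
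\begin{equation}\label{eq:goal}
\Pr(\mathcal E\text{ and no vertex of $W$ is crowded})\le e^{-\tau|Z|}.
\end{equation}

We define a {\em modified search}, which differs only in how line~\ref{line:query} is answered for $y\in W$. Suppose this is the $j$th time the line is executed for $y$. If an earlier answer for $y$ was yes, the answer is no. Otherwise the answer is yes with probability $1/(\Lambda-j+1)$, using a fresh coin. This is well defined, because some answer is yes by the time $j=\Lambda$.

Fix any $R$ for which no vertex of $W$ is crowded. In the real search, the $j$th query about $y\in W$ asks whether $j_y$ equals a particular slot, and different queries name different slots. The search depends on $j_y$ only through the answers to these queries. Conditioned on the history, with $j-1$ negative answers for $y$, the slot $j_y$ is thus uniform over the other $\Lambda-j+1$ values. The answer is then yes with probability $1/(\Lambda-j+1)$, whatever the size of $R_y$. So for every such $R$, the two searches have the same distribution. It follows that the left side of \eqref{eq:goal} is at most the probability of $\mathcal E$ in the modified search.

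In the modified search, fix $R\setminus U$, all slots and orderings, and all the fresh coins. These are independent of $R\cap U$. A vertex outside $W$ has no out-neighbor in $U$, so its link, or its silence, is now determined. The answers for vertices of $W$ are determined by the coins and the history. The modified search is therefore a deterministic procedure that needs to know whether a vertex $x\in U$ lies in $R$ only once it touches $x$.

For each $y\in Z$, regard the first touch of each of the first $\kappa$ touched vertices of $N^+(y)$ as a trial, which succeeds if that vertex lies in $R$. Each trial succeeds with conditional probability $\rho$. By \eqref{eq:trials}, $\mathcal E$ has probability at most $(1-\rho)^{\kappa|Z|}\le e^{-\tau|Z|}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
We put $v$ in $B$ if it is of at least one of the following types.
\begin{enumerate}
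\item[(i)] $v$ is crowded.
\item[(ii)] $v$ is late, and no vertex within distance $2$ of $v$ is crowded.
\item[(iii)] $v$ is unlucky, and no vertex within distance $2$ of $v$ is crowded.
\end{enumerate}

No vertex is crowded in mode (b). In mode (a), $|R_v|$ is binomial with mean at most $\Delta^{1/3}\le\Lambda/6$. The Chernoff bound then gives $\Pr(|R_v|>\Lambda)\le2^{-\Lambda}\le e^{-\tau}$, using $\tau\le\Delta^{1/3}$. These events are independent for vertices with disjoint neighborhoods.

Together with Lemmas~\ref{lem:late} and~\ref{lem:unlucky}, this shows the following for each of the three types and each $Z'\subseteq Z$: all vertices of $Z'$ have that type with probability at most $e^{-\tau|Z'|}$. There are $3^{|Z|}$ ways to assign types to the vertices of $Z$, and in each of them some type is used at least $|Z|/3$ times. A union bound proves the first property.

Now let $v$ be at distance more than $3$ from $B$. Then no vertex within distance $3$ of $v$ is crowded. As $v$ and its neighbors lie outside $B$, none of them is late or unlucky, so Lemma~\ref{lem:degree} applies. In mode (a) we have $\Lambda(\Lambda+1)\le56\Delta^{2/3}$, and hence $\kappa+m\le 57\tau\Delta^{2/3}+2\le60\tau\Delta^{2/3}$. In mode (b) we have $\Lambda(\Lambda+1)\le6\Delta^2$, and hence $\Delta+m\le8\tau\Delta^2$.
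\end{proof}

\section{From out-degree reduction to a spanning forest}\label{sec:forest}

We need two lemmas that are versions of known results, from \cite{JN17} and from \cite{Bec91,BEPS16} respectively. Their proofs are in the appendix.

\begin{lemma}\label{lem:cleanup}
Let $d\ge2$ be an integer, and let $F\subseteq G$ be a subgraph in which each vertex knows its own edges. There is a deterministic algorithm that announces a subgraph of $F$ with the same components as $F$. If every component of $F$ has at most $S$ vertices, it takes $O(d+\log S/\log d)$ rounds. It does not need to know $S$.
\end{lemma}

\begin{lemma}\label{lem:shatter}
Let $H$ have degree at most $D$, where $D\ge2$. Let $B$ be a random vertex set such that $\Pr(Z\subseteq B)\le(8D^{14})^{-|Z|}$ for every set $Z$ of vertices at pairwise distance at least $3$. Then for every integer $z\ge1$, with probability at least $1-n2^{-z}$, every connected subgraph of $H$ whose vertices are all within distance $4$ of $B$ has fewer than $zD^7$ vertices.
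\end{lemma}

\subsection{The algorithm}

We may assume that $n$ is larger than any given constant. Let $d=\lceil\log\log n/\log\log\log n\rceil$. Let $D_0$ be an absolute constant such that, for all $D>D_0$,
\begin{equation}\label{eq:D0}
D^{0.01}\ge60\qquad\text{and}\qquad 3\exp(-D^{0.01}/3)\le\frac1{8D^{14}} .
\end{equation}

The subroutine $\repair$ takes a bound on degrees and enforces it. In one round, each vertex says whether it violates the bound. Let $F$ be the set of live edges incident to violators. If there is a violator, the players run the algorithm of Lemma~\ref{lem:cleanup} on $F$ and then delete $F$ from $H$.

\begin{algorithm}[H]
\caption{Spanning forest.}\label{algo:main}
\begin{algorithmic}[1]
\State $H\leftarrow G$, \ $D\leftarrow n$
\While{$D>D_0$} \Comment{one phase; $H$ has total degree at most $D$}
 \State Set $\tau\leftarrow D^{0.01}$, and orient each live edge toward its larger endpoint
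 \State $\reduce$ in mode (a) with $\Delta=D$; \ $\repair$(out-degree $\le D^{0.69}$)
 \State $\reduce$ in mode (a) with $\Delta=D^{0.69}$; \ $\repair$(out-degree $\le D^{0.48}$)
 \State $\reduce$ in mode (b) with $\Delta=D^{0.48}$; \ $\repair$(total degree $\le D^{0.98}$)
 \State $D\leftarrow D^{0.98}$
\EndWhile
\State Announce all live edges
\State \Return the lexicographically first spanning forest of the announced edges
\end{algorithmic}
\end{algorithm}

\subsection{Analysis}

\begin{lemma}\label{lem:correct}
Algorithm~\ref{algo:main} always outputs a spanning forest of $G$. Every call to $\reduce$ meets the hypotheses of Lemma~\ref{lem:reduce}, on a graph of total degree at most $D$.
\end{lemma}
\begin{proof}
Only edges of $G$ are announced, and a live edge is deleted only after its endpoints have been joined by announced edges. So the announced and live edges together always have the same components as $G$. At the end, all live edges are announced.

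After a call to $\repair$, the violators have no live edges and no other vertex has gained any, so the stated bound holds. This justifies the value of $\Delta$ in each call and the value of $D$ in each phase. Finally, both calls in mode (a) have $\Delta^{1/3}\ge D^{0.23}\ge\tau$.
\end{proof}

\begin{lemma}\label{lem:repair}
Fix a call to $\reduce$ and condition on everything before it. With probability at least $1-n^{-c-1}$, the call to $\repair$ that follows it takes
\begin{itemize}
\item one round, if $D\ge D^*:=(3(c+3)\ln n)^{100}$;
\item $O(\log\log n/\log\log\log n)$ rounds, otherwise.
\end{itemize}
\end{lemma}
\begin{proof}
Let $B$ be the set from Lemma~\ref{lem:reduce}. By \eqref{eq:D0},
\[
60\tau D^{2/3}\le D^{0.69},\qquad 60\tau(D^{0.69})^{2/3}\le D^{0.48},\qquad 8\tau(D^{0.48})^2\le D^{0.98}.
\]
So in each of the three calls, every violator is within distance $3$ of $B$. Hence every endpoint of an edge of $F$ is within distance $4$ of $B$.

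If $D\ge D^*$, then $\tau\ge3(c+3)\ln n$. Applying Lemma~\ref{lem:reduce} to single vertices gives $\Pr(B\ne\emptyset)\le3ne^{-\tau/3}\le n^{-c-1}$. When $B$ is empty there is no violator.

Suppose instead that $D<D^*$. By Lemma~\ref{lem:reduce} and \eqref{eq:D0}, the set $B$ meets the hypothesis of Lemma~\ref{lem:shatter}. Take $z=\lceil(c+2)\log_2n\rceil$. With probability at least $1-n^{-c-1}$, every component of $F$ then has at most $S=zD^7=(\log n)^{O(1)}$ vertices. Since $\log d=\Theta(\log\log\log n)$, Lemma~\ref{lem:cleanup} gives the stated number of rounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Correctness is Lemma~\ref{lem:correct}. Each phase multiplies $\log D$ by $0.98$. So there are $O(\log\log n)$ phases, and only $O(\log\log D^*)=O(\log\log\log n)$ of them have $D<D^*$.

There are fewer than $n$ calls to $\repair$, so with probability at least $1-n^{-c}$ the conclusion of Lemma~\ref{lem:repair} holds for all of them. The calls to $\reduce$ take four rounds each, and the final announcement takes at most $D_0$ rounds. The total number of rounds is then
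\[
O(\log\log n)+O(\log\log\log n)\cdot O\!\left(\frac{\log\log n}{\log\log\log n}\right)+D_0=O(\log\log n).\qedhere
\]
\end{proof}

\begin{remark}\label{rem:open}
\textup{We have not optimized the constants, and $D_0$ is very large. We have also not shown that $\log\log n$ rounds are necessary. With $O(\log n)$-bit messages, the only lower bound we know for randomized algorithms is that one round does not suffice \cite{Yu21}. Our argument does not address deterministic algorithms or minimum-weight spanning forests.}
\end{remark}

\begin{thebibliography}{CLM{\etalchar{+}}18}

\bibitem[AGM12]{AGM12} K.~J. Ahn, S.~Guha, and A.~McGregor. Analyzing graph structure via linear measurements. In {\em SODA}, 2012.

\bibitem[Bec91]{Bec91} J.~Beck. An algorithmic approach to the Lov\'asz local lemma. I. {\em Random Structures \& Algorithms}, 2(4), 1991.

\bibitem[BEPS16]{BEPS16} L.~Barenboim, M.~Elkin, S.~Pettie, and J.~Schneider. The locality of distributed symmetry breaking. {\em J. ACM}, 63(3), 2016.

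\bibitem[CLM{\etalchar{+}}18]{CLMMOS18} A.~Czumaj, J.~{\L}\k{a}cki, A.~M\k{a}dry, S.~Mitrovi\'c, K.~Onak, and P.~Sankowski. Round compression for parallel matching algorithms. In {\em STOC}, 2018.

\bibitem[Coh97]{Coh97} E.~Cohen. Size-estimation framework with applications to transitive closure and reachability. {\em J. Comput. Syst. Sci.}, 55(3), 1997.

\bibitem[GP16]{GP16} M.~Ghaffari and M.~Parter. MST in log-star rounds of congested clique. In {\em PODC}, 2016.

\bibitem[HKT{\etalchar{+}}19]{HKTZZ19} J.~Holm, V.~King, M.~Thorup, O.~Zamir, and U.~Zwick. Random $k$-out subgraph leaves only $O(n/k)$ inter-component edges. In {\em FOCS}, 2019.

\bibitem[HL26]{HL26} J.~Holm and D.~R. Lolck. Deterministic distributed graph connectivity sketching: Beating the naive sketch. arXiv:2611.32155, 2026.

\bibitem[HPP{\etalchar{+}}15]{HPPSS15} J.~W. Hegeman, G.~Pandurangan, S.~V. Pemmaraju, V.~B. Sardeshmukh, and M.~Scquizzato. Toward optimal bounds in the congested clique: Graph connectivity and MST. In {\em PODC}, 2015.

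\bibitem[JN17]{JN17} T.~Jurdzi\'nski and K.~Nowicki. Brief announcement: On connectivity in the broadcast congested clique. In {\em DISC}, 2017.

\bibitem[JN18]{JN18} T.~Jurdzi\'nski and K.~Nowicki. MST in $O(1)$ rounds of congested clique. In {\em SODA}, 2018.

\bibitem[KKT95]{KKT95} D.~R. Karger, P.~N. Klein, and R.~E. Tarjan. A randomized linear-time algorithm to find minimum spanning trees. {\em J. ACM}, 42(2), 1995.

\bibitem[KNP{\etalchar{+}}17]{KNPWWY17} M.~Kapralov, J.~Nelson, J.~Pachocki, Z.~Wang, D.~P. Woodruff, and M.~Yahyazadeh. Optimal lower bounds for universal relation, and for samplers and finding duplicates in streams. In {\em FOCS}, 2017.

\bibitem[LPPP05]{LPPP05} Z.~Lotker, B.~Patt-Shamir, E.~Pavlov, and D.~Peleg. Minimum-weight spanning tree construction in $O(\log\log n)$ communication rounds. {\em SIAM J. Comput.}, 35(1), 2005.

\bibitem[MT16]{MT16} P.~Montealegre and I.~Todinca. Brief announcement: Deterministic graph connectivity in the broadcast congested clique. In {\em PODC}, 2016.

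\bibitem[NI92]{NI92} H.~Nagamochi and T.~Ibaraki. A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph. {\em Algorithmica}, 7, 1992.

\bibitem[NY19]{NY19} J.~Nelson and H.~Yu. Optimal lower bounds for distributed and streaming spanning forest computation. In {\em SODA}, 2019.

\bibitem[PP19]{PP19} S.~Pai and S.~V. Pemmaraju. Connectivity lower bounds in broadcast congested clique. In {\em PODC}, 2019.

\bibitem[RT26]{RT26} P.~Robinson and M.~M. Tan. Polynomial lower bounds for distributed graph sketching with tiny error: Connectivity and spanning tree construction. arXiv:2609.05795, 2026.

\bibitem[Yu21]{Yu21} H.~Yu. Tight distributed sketching lower bound for connectivity. In {\em SODA}, 2021.

\end{thebibliography}

\appendix
\section{Appendix}

\subsection{Solving small components deterministically}

The algorithm below follows the approach of \cite{JN17}. We include it because we need the running time in terms of the size of the components.

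\begin{proof}[Proof of Lemma~\ref{lem:cleanup}]
In this proof, neighbors and edges are those of $F$. The players maintain a public partition of the vertices into {\em groups}, each connected by announced edges of $F$. Groups are ordered by their smallest vertex, and each is either active or retired. Initially every vertex forms an active group.

While some group is active, the vertices of active groups perform the following three rounds.
\begin{enumerate}
\item Each vertex says whether it has neighbors in at least $d$ active groups other than its own. A group is {\em heavy} if one of its vertices says yes.
\item Each vertex that has a neighbor in a heavy group other than its own announces an edge to the first such group.
\item Each vertex $v$ of a heavy group $C$ checks whether one of its neighbors has just announced an edge to a group preceding $C$. If so, $v$ announces its edge to one such neighbor.
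\end{enumerate}
The active groups are then merged along the announced edges. A resulting group stays active if it contains a heavy group, and otherwise it retires.

Every announced edge has an endpoint in a heavy group. So a retiring group is an old group that was not heavy. Each of its vertices has neighbors in fewer than $d$ other groups that were active at the start of the iteration, and it remembers one edge to each of them. Once no group is active, all remembered edges are announced in $d$ further rounds.

For correctness, consider an edge $uv$ of $F$, where $u$ retires no later than $v$. At the start of the iteration in which $u$ retires, the group of $v$ is active. Either that group contains $u$, or $u$ remembers an edge to it. In both cases $u$ and $v$ end up joined by announced edges.

For the running time, we show that each group that stays active contains at least $d$ old active groups. Let $C$ be the first heavy group in it. Some $v\in C$ has neighbors $u_1,\ldots,u_d$ in distinct active groups other than $C$. In the second round, each $u_i$ announces an edge to $C$ or to an earlier heavy group. If some $u_i$ chose an earlier group, then in the third round $v$ would join $C$ to an earlier heavy group, contradicting the choice of $C$. So all $u_i$ choose $C$, and their groups merge with it.

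Each iteration therefore divides the number of active groups in each component of $F$ by at least $d$. None is left after $\lfloor\log_dS\rfloor+1$ iterations.
\end{proof}

\subsection{Proof of the shattering lemma}

\begin{proof}[Proof of Lemma~\ref{lem:shatter}]
Let $H'$ be the graph that joins two distinct vertices when their distance in $H$ is at most $13$. Its degree is at most $D^{14}$. There are at most $4^z$ rooted ordered trees on $z$ vertices, and each has at most $nD^{14(z-1)}$ embeddings in $H'$. So at most $n(4D^{14})^z$ sets of size $z$ are connected in $H'$.

By a union bound, with probability at least $1-n2^{-z}$, the set $B$ contains no $z$ vertices that are connected in $H'$ and at pairwise distance at least $3$ in $H$. Assume this is the case.

Let $C$ be the vertex set of a connected subgraph of $H$ lying within distance $4$ of $B$. Among the vertices of $B$ within distance $4$ of $C$, choose a maximal subset $Z$ with pairwise distances at least $3$. By maximality, every vertex of $C$ is within distance $6$ of $Z$. Hence $|C|\le|Z|D^7$.

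For $v\in C$, let $Z_v$ be the nonempty set of vertices of $Z$ within distance $6$ of $v$. These sets cover $Z$. If $u,v\in C$ are equal or adjacent, then any two vertices of $Z_u\cup Z_v$ are at distance at most $13$. Since $C$ is connected in $H$, it follows that $Z$ is connected in $H'$.

If $|Z|\ge z$, then $Z$ has a subset of size exactly $z$ that is connected in $H'$, which we have excluded. So $|Z|<z$, and $|C|<zD^7$.
\end{proof}

\end{document}
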